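\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\x}{\times}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Bc}{\overline{B}}
\DeclareMathOperator{\supp}{supp}

\title{Infinite Packing Property of Contact Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the large scale rigidity of contact balls need not come with any volume obstruction. Let $B^{2n}(R)$ be the ball of capacity $R$ in $\R^{2n}$. By theorems of Chiu and Fraser, if $R\geq1$ then $B^{2n}(R)\x\Sp$ cannot be squeezed into a smaller contact ball. We prove that if $1\leq R<n-1$, then the infinite cylinder $B^{2n-2}(R)\x\R^2\x\Sp$ can nevertheless be squeezed into a bounded domain. In particular, infinitely many disjoint copies of the rigid ball $B^{2n}(R)\x\Sp$ fit into a single ball $B^{2n}(C)\x\Sp$. For fixed $R$ and large $n$, one can take $C$ as close as desired to $2R$, which is the room that symplectic geometry requires for just two balls.
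\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Contact Squeezability and Volume}\ \\

A symplectic embedding has two basic constraints to respect. It preserves volume, and it obeys Gromov's non-squeezing theorem \cite{Gr}. The second has a contact analogue at large scale. This paper is about the first.

Identify $\R^{2n}$ with $\C^n$, write $z_j=q_j+ip_j$ and $x_j=\pi|z_j|^2$, and let $\Sp=\R/\Z$. The \textsl{prequantization space} is $V_n=\R^{2n}\x\Sp$ with the contact form
$$
\alpha=dt+\lambda,\qquad \lambda=\tfrac12\sum_j(q_jdp_j-p_jdq_j).
$$
We label balls by capacity rather than by radius: $B^{2n}(R)=\{x_1+\dots+x_n<R\}$, with closure $\Bc^{2n}(R)$. Let $\G$ be the group of time-one maps of compactly supported contact isotopies of $V_n$.

\begin{defn}\label{sq}
Let $X\subset\R^{2n}$ be closed and $U\subset\R^{2n}$ open. We say that $X\x\Sp$ can be squeezed into $U\x\Sp$ if there is a map $\Theta:X\x\Sp\to U\x\Sp$ which, on each compact subset of $X\x\Sp$, coincides with some element of $\G$.
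\end{defn}

For compact $X$ this is the notion of Eliashberg, Kim and Polterovich \cite{EKP}. The reference to $\G$ is essential, since they show that every contact ball admits a contact embedding into every other one. They also discovered that the squeezing problem has a preferred scale.

\begin{thm}[Eliashberg-Kim-Polterovich \cite{EKP}]
Let $n\geq2$. If $X$ is a compact subset of $B^2(1)\x\R^{2n-2}$, then $X\x\Sp$ can be squeezed into $B^{2n}(r)\x\Sp$ for every $r>0$. If $[r,R]$ contains a positive integer, then $\Bc^{2n}(R)\x\Sp$ cannot be squeezed into $B^2(r)\x\R^{2n-2}\x\Sp$.
\end{thm}

For balls, the integrality assumption was later removed.

\begin{thm}[Chiu \cite{Ch}, Fraser \cite{Fr}]\label{chiu}
If $1\leq r<R$, then $\Bc^{2n}(R)\x\Sp$ cannot be squeezed into $B^{2n}(r)\x\Sp$.
\end{thm}

There are generating function proofs by Sandon \cite{Sa} and Fraser-Sandon-Zhang \cite{FSZ}, and Zhang \cite{Zh} has developed Chiu's invariant into contact capacities, which apply to large convex toric domains. See \cite{Ul} for a survey. These results suggest a dichotomy. Below capacity $1$, the quantum scale, contact domains are flexible. Above it they behave like the symplectic domains they come from.

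The most elementary property of a symplectic ball is that it takes up room. If $N\geq2$ disjoint closed balls of capacity $R$ embed symplectically into $B^{2n}(C)$, then
\begin{equation}\label{classical}
2R<C\qquad\text{and}\qquad NR^n<C^n .
\end{equation}
The first inequality is Gromov's two ball theorem \cite{Gr}. Siegel and Yao \cite{SY} conjectured that there are no further obstructions when $n\geq3$, and a solution of this packing problem has been announced in \cite{OA}. Contactomorphisms do not preserve volume, but neither do they preserve the symplectic form, and Theorem \ref{chiu} holds all the same. So it is natural to ask whether rigid contact balls obey some version of the second inequality in (\ref{classical}), however weak.

We prove that in the whole range $1\leq R<n-1$ they do not. The main result of this paper is the following.

\begin{thm}\label{main}
Let $k$ be an integer and $1\leq R<k\leq n-1$. If
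$$
R'>\frac{R(k-1)}{k-R}\qquad\text{and}\qquad k'>k,
$$
then the infinite cylinder $\Bc^{2n-2}(R)\x\R^2\x\Sp$ can be squeezed into the bounded domain $B^{2n-2}(R')\x B^2(k')\x\Sp$.
\end{thm}

For instance, $\Bc^4(\frac32)\x\R^2\x\Sp$ can be squeezed into $B^6(C)\x\Sp$ for every $C>5$. The cylinder of Theorem \ref{main} contains the disjoint balls
$$
B_j=\Bc^{2n}(R)+\big(0,\dots,0,3j\sqrt{R/\pi}\big),\qquad j\in\Z,
$$
each of which is rigid by Theorem \ref{chiu}. In high dimensions very little room is needed to hold all of them.

\begin{thm}\label{packing}
Let $1\leq R<n-1$ and
$$
C>C_n(R):=2R\,\frac{n-2}{n-1-R}+\frac{n-1}{2^{n-1}} .
$$
Then $\Bc^{2n-2}(R)\x\R^2\x\Sp$ can be squeezed into $B^{2n}(C)\x\Sp$. In particular, so can the infinite disjoint union $\bigcup_{j\in\Z}B_j\x\Sp$. If $n\geq2R+2$, the same holds for $C=4R$.
\end{thm}

Note that $C_n(R)\to2R$ as $n\to\infty$. Thus, however large $R$ is, in sufficiently high dimension the first inequality of (\ref{classical}) alone guarantees a contact packing by any number of balls. To our knowledge, all contact squeezings in $V_n$ in the earlier literature that violate the volume inequality concern domains below the quantum scale. One consequence is that rigid balls have no uniform recurrence time.

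\begin{cor}\label{recurrence}
Let $1\leq R<n-1$ and $C>C_n(R)$. There is $\Phi\in\G$ such that $\mathcal{B}=\Phi(\Bc^{2n}(R)\x\Sp)$ lies in $B^{2n}(C)\x\Sp$ and has the following property. For every $N$ there is a contact isotopy, compactly supported in $B^{2n}(C)\x\Sp$, whose time-one map $g$ makes $\mathcal{B},g(\mathcal{B}),\dots,g^N(\mathcal{B})$ pairwise disjoint.
\end{cor}

The phenomenon is not tied to balls, or to a single unbounded direction.

\begin{thm}\label{general}
Let $K\subset\R^{2m}$ be compact, and let $F:\R^{2m}\to\R^d$ be a proper smooth map with Poisson commuting components. Assume that each fiber of $F$ that meets $K$ can be moved into $B^2(1)\x\R^{2m-2}$ by a compactly supported Hamiltonian diffeomorphism. Then $K\x\R^2\x\Sp$ can be squeezed into a bounded domain. In particular, this holds if $\min_ix_i<1$ on $K$.
\end{thm}

\begin{thm}\label{several}
Let $\ell\geq1$, and let $K\subset\R^{2m}$ be a compact set on which $\min_ix_i<1/\ell$, for example $\Bc^{2m}(R)$ with $R<m/\ell$. There is a bounded open set $U$ such that $X\x\Sp$ can be squeezed into $U\x\Sp$ for every compact $X\subset K\x\R^{2\ell}$.
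\end{thm}

The threshold $n-1$ has a quasi-classical interpretation, in the spirit of \cite{EKP}. The states of the harmonic oscillator in $\R^{2m}$ correspond to the Bohr-Sommerfeld tori, on which $x_1,\dots,x_m$ are positive integers. The ball $B^{2m}(R)$ exceeds the quantum scale as soon as $R>1$, but it contains such a torus only when $R>m$. In between, the cylinder $B^{2m}(R)\x\R^2$ has infinite volume and no Bohr-Sommerfeld torus. Our results suggest that if contact geometry measures a volume, then it is the number of these tori.

This last sentence is a heuristic, and we should be clear about what is not proved. We do not decide whether a volume obstruction appears when $R\geq n-1$, and in particular we do not treat the limit $R\to\infty$ in a fixed dimension. Nor do we prove that the factor $2$ in Theorem \ref{packing} is necessary. By Theorem \ref{chiu}, it cannot be replaced by a number less than $1$ when $R>1$.

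\subsection{Positive Loop Formalism}\ \\

Write $n=m+1$ and regard $V_n$ as $V_m\x\C$. A positive contact Hamiltonian $h(\theta,y)$ on $V_m$, periodic in the time $\theta$, defines a domain in $V_n$: over $y\in V_m$ we take the planar region whose boundary is the graph of $h(\cdot,y)$ in action-angle coordinates. In \textbf{section \ref{manifold}} we show that this domain only changes by a contact isotopy when the path generated by $h$ is deformed through positive paths with fixed endpoints. This is a variant of a lemma of Eliashberg-Polterovich \cite[Lemma 3.1.B]{EP}, used in \cite[Section 1.7]{EKP}. There the paths live on the sphere $\mathbb{S}^{2n-1}$ and the time is the coordinate $t$. Here they live on $V_m$ and the time is an angle in the last factor, as in the regions under graphs of Lalonde-McDuff \cite{LM}.

The Reeb flow of $V_m$ is a positive loop with Hamiltonian $1$. Its conjugates are again positive loops, and their Hamiltonians are large wherever the conjugating map contracts the contact form. In \textbf{section \ref{contraction}} we give an explicit flow which contracts any compact part of $\{x_i<1\}$ as strongly as we wish, while keeping it bounded. So at the cost of one unit of area in $\C$, our domain can be made arbitrarily wide over such a set. Contracting flows are used in a related way by Courte-Massot \cite{CM}, and by Hedicke-Shelukhin \cite{HS} to bound the contact Hofer norm. The special role of the periodic Reeb flow under conjugation is familiar from \cite{Sa} and \cite{FPR}.

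A ball of capacity $R>1$ does not lie in any one of the sets $\{x_i<1\}$. But if $R<k\leq m$, it is covered by $k$ of them, and the functions $x_i$ commute. In \textbf{section \ref{cylinders}} we use the commutation to move the $k$ pieces into different angular sectors of $\C$, where each is treated by its own contraction. The total cost is $k$, whatever the length of the cylinder. Commuting partitions of unity play a comparable role, on the side of rigidity, in Entov-Polterovich \cite{EnP}.

The theorems are deduced in \textbf{section \ref{proof}}. The argument is elementary, apart from the few facts on symplectic embeddings listed in the \textbf{Appendix}.

\section{The Contact Manifold $\R^{2m}\x\Sp\x\C$}\label{manifold}

\subsection{Contact Hamiltonians}\ \\

Let $\rho_\sigma(z,t)=(z,t+\sigma)$ be the Reeb flow of $V_m$, so that $\rho_1=Id$. A function $H$ on $V_m$ determines a contact vector field $X_H$ with
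$$
\alpha(X_H)=H,\qquad L_{X_H}\alpha=(\p_tH)\,\alpha .
$$
It follows that
\begin{equation}\label{bracket}
\alpha([X_G,X_H])=X_G(H)-H\,\p_tG .
\end{equation}

We will use two standard consequences. First, by cutting off its Hamiltonian, a contact isotopy can be made compactly supported in any neighborhood of the trace of a given compact set, without changing it near that set. Second, if $H$ does not depend on $t$, then its flow preserves $\alpha$, commutes with $\rho_\sigma$, and covers a Hamiltonian flow of $\R^{2m}$. Hence every compactly supported Hamiltonian diffeomorphism lifts to an element of $\G$ that preserves $\alpha$. By (\ref{bracket}), Poisson commuting functions on $\R^{2m}$ generate commuting contact flows.

\subsection{Domains Associated to Positive Paths}\ \\

Write $V_{m+1}=V_m\x\C$, with $z_{m+1}=\sqrt{u/\pi}\,e^{-2\pi i\theta}$ and $\theta\in\Sp$. Then $u=x_{m+1}$, and the standard contact form of $V_{m+1}$ is $\alpha-u\,d\theta$, where $\alpha$ is that of $V_m$. To a smooth function $h:\Sp\x V_m\to(0,\infty)$ we associate the closed domain
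$$
\U(h)=\{(y,z_{m+1})\ |\ u\leq h(\theta,y)\}\subset V_{m+1}.
$$
We also regard $h$ as a contact Hamiltonian on $V_m$ that depends on the time $\theta$. For a compact set $A\subset\R^{2m}$, put
$$
\mathcal{Z}_A=(A\x\Sp)\x\C\subset V_{m+1}.
$$

\begin{lem}\label{path}
Let $h^a:\Sp\x V_m\to(0,\infty)$, $a\in[0,1]$, be a smooth family. Assume that
\begin{enumerate}
\item outside $A\x\Sp$, the function $h^a$ depends neither on $a$ nor on $y$;
\item the time-one map of the isotopy $\phi^a_\theta$ generated by $h^a$ does not depend on $a$.
\end{enumerate}
Then there is a contact isotopy of $V_{m+1}$, compactly supported in $\mathcal{Z}_A$, whose time-one map carries $\U(h^0)$ onto $\U(h^1)$. If $h^a$ depends smoothly on a further parameter, with $A$ fixed, then the isotopy can be chosen to do so as well.
\end{lem}

\begin{proof}
By (1), the isotopies $\phi^a_\theta$ are defined for all $\theta\in\R$, preserve $A\x\Sp$, and do not depend on $a$ outside this set. Define $G^a(\theta,y)$ by $\p_a\phi^a_\theta=X_{G^a}\circ\phi^a_\theta$. It vanishes outside $A\x\Sp$. Since $\phi^a_{\theta+1}=\phi^a_\theta\circ\phi^a_1$, assumption (2) shows that $G^a$ is $1$-periodic in $\theta$.

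Drop the index $a$. Equality of the mixed derivatives of $\phi$ gives $\p_aX_h-\p_\theta X_G=-[X_G,X_h]$. Applying $\alpha$ and using (\ref{bracket}), we get
\begin{equation}\label{mixed}
\p_ah+X_G(h)=\p_\theta G+h\,\p_tG .
\end{equation}

On $\{u>0\}$ consider the vector field
$$
Y=X_G+(\p_\theta G+u\,\p_tG)\,\p_u .
$$
We have $L_Y\alpha=(\p_tG)\alpha+(\p_\theta G)d\theta$ and $L_Y(u\,d\theta)=(\p_\theta G+u\,\p_tG)d\theta$. Hence
$$
L_Y(\alpha-u\,d\theta)=(\p_tG)(\alpha-u\,d\theta),\qquad(\alpha-u\,d\theta)(Y)=G .
$$
So $Y$ is the contact vector field of $G$, viewed as a function on $\{u>0\}\subset V_{m+1}$. By (\ref{mixed}),
$$
(\p_a+Y)(u-h)=(\p_tG)(u-h).
$$
Therefore the flow of $Y$ carries the hypersurface $\{u=h^0\}$ onto $\{u=h^a\}$.

By (1), the values of all the $h^a$ lie in a compact interval of $(0,\infty)$. Choose $\chi(u)$ equal to $1$ near this interval and compactly supported in $(0,\infty)$. The Hamiltonian $\chi(u)G^a$ is smooth on $V_{m+1}$ and has compact support in $\mathcal{Z}_A$. Its flow carries $\{u=h^0\}$ onto $\{u=h^a\}$ and fixes $\{u=0\}$, so it carries $\U(h^0)$ onto $\U(h^a)$. The only choice made was that of $\chi$, which can be made smoothly in a parameter.
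\end{proof}

\section{Construction of the Contraction}\label{contraction}

\subsection{Shrinkable Sets}\ \\

For a contactomorphism $\psi$ of $V_m$ that is isotopic to the identity, define a positive function $w_\psi$ by
$$
\psi^*\alpha=\frac{\alpha}{w_\psi}.
$$
Thus $w_\psi$ is large where $\psi$ contracts, and $w_\psi=1$ outside the support of $\psi$.

\begin{lem}\label{loop}
The loop $\sigma\mapsto\psi^{-1}\rho_\sigma\psi$, $\sigma\in\Sp$, is generated by the Hamiltonian $w_\psi$.
\end{lem}

\begin{proof}
Its vector field $X$ satisfies $\psi_*X=\p_t$. So $\alpha(X)=w_\psi\cdot(\psi^*\alpha)(X)=w_\psi$.
\end{proof}

\begin{defn}
A compact set $X\subset\R^{2m}$ is \textbf{shrinkable} in an open set $\Omega\supset X$ if there is a contact flow $\psi^\tau$, compactly supported in $\Omega\x\Sp$, such that $w_{\psi^\tau}\to\infty$ uniformly on $X\x\Sp$ as $\tau\to+\infty$.
\end{defn}

This notion is invariant under compactly supported Hamiltonian diffeomorphisms, because their lifts preserve $\alpha$.

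\subsection{Hyperbolic Rotations}\ \\

\begin{prop}\label{shrink}
Let $\delta<1$ and let $X\subset\{x_i\leq\delta\}$ be compact. Let $X'$ be the compact set of all points $z'\in\R^{2m}$ whose action coordinates have the form
\begin{equation}\label{trace}
x_i'=1-c(1-x_i),\qquad x_j'=c\,x_j\quad(j\neq i),\qquad 0\leq c\leq\frac1{1-x_i},
\end{equation}
where $x_1,\dots,x_m$ are the action coordinates of some point of $X$. Then $X$ is shrinkable in every open set $\Omega\supset X'$.
\end{prop}

\begin{proof}
Let $\C^{m+1}$ have coordinates $(z_0,z)$ and Liouville form $\lambda$, and put $s=\pi|z_0|^2$. Setting $z_0=e^{2\pi it}/\sqrt\pi$ identifies $(V_m,\alpha)$ with the hypersurface $(\{s=1\},\lambda)$. The radial projection $\Pi(Z)=Z/\sqrt{s(Z)}$ from $\{z_0\neq0\}$ onto this hypersurface satisfies $\Pi^*\alpha=\lambda/s$.

Consider the real linear flow $M_\tau$ that fixes $z_j$ for $j\neq0,i$ and acts by
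$$
(z_0,z_i)\mapsto(z_0\cosh\tau+\bar z_i\sinh\tau,\ z_i\cosh\tau+\bar z_0\sinh\tau).
$$
A direct computation shows that it preserves $dz_0\wedge d\bar z_0+dz_i\wedge d\bar z_i$ and $|z_0|^2-|z_i|^2$. Being linear and symplectic, it preserves $\lambda$. Its vector field commutes with dilations, so it descends through $\Pi$ to a contact vector field $W$ on $V_m$.

Take a point $y\in X\x\Sp$ with action coordinates $x_1,\dots,x_m$, and put $s_\tau=s(M_\tau y)$. The conserved quantity gives
$$
s_\tau\geq s_\tau-\pi|z_i(M_\tau y)|^2=1-x_i>0 .
$$
Hence the trajectory of $W$ through $y$ exists for all time and equals $\Pi(M_\tau y)$. Its action coordinates are given by (\ref{trace}) with $c=1/s_\tau$, so it stays in $X'\x\Sp$. Moreover $(\Pi\circ M_\tau)^*\alpha=\alpha/s_\tau$ at $y$, and for $\tau\geq0$,
$$
\sqrt{s_\tau}\geq\cosh\tau-\sqrt{x_i}\,\sinh\tau\geq(1-\sqrt\delta)\cosh\tau .
$$
Now multiply the Hamiltonian of $W$ by a function that equals $1$ near $X'\x\Sp$ and has compact support in $\Omega\x\Sp$. The resulting flow $\psi^\tau$ has $w_{\psi^\tau}(y)=s_\tau$, which tends to infinity uniformly in $y$.
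\end{proof}

Summing (\ref{trace}) gives $\sum_jx_j'=1+c(\sum_jx_j-1)$. So we obtain

\begin{cor}\label{ballshrink}
Let $\delta<1\leq R$. The set $\Bc^{2m}(R)\cap\{x_i\leq\delta\}$ is shrinkable in $B^{2m}(R')$ for every $R'>1+\frac{R-1}{1-\delta}$.
\end{cor}

\section{Contact Isotopies of Cylinders}\label{cylinders}

This section is devoted to the following general squeezing principle.

\begin{thm}\label{principle}
Let $\Omega\subset\R^{2m}$ be open. Let $H_1,\dots,H_k:\R^{2m}\to[0,1]$ be smooth, compactly supported, Poisson commuting functions, such that each $\supp H_i$ is shrinkable in $\Omega$. Put $K=\{H_1+\dots+H_k\geq1\}$. Then for every $k'>k$, the cylinder $K\x\R^2\x\Sp$ can be squeezed into
$$
\mathcal{T}=\Omega\x B^2(k')\x\Sp .
$$
\end{thm}

\subsection{Cylinders of Finite Length}\ \\

Put $\mathcal{X}_L=K\x\Bc^2(L)\x\Sp$.

\begin{prop}\label{finite}
There is a smooth family $\Phi_L\in\G$, $L\geq1$, with $\Phi_L(\mathcal{X}_L)\subset\mathcal{T}$.
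\end{prop}

\begin{proof}
Let $\psi_i^\tau$ be a flow that shrinks $\supp H_i$ in $\Omega$, and write $w_i^\tau=w_{\psi_i^\tau}$. Choose a compact set $A\subset\Omega$ such that $A\x\Sp$ contains the supports of all the $H_i$ and $\psi_i^\tau$. Choose a smooth function $\tau=\tau(L)\geq0$ such that $w_i^{\tau}\geq L$ on $\supp H_i\x\Sp$ for all $i$. Since $w_i^\tau$ is positive and $H_i\leq1$,
\begin{equation}\label{dominate}
LH_i\leq w_i^{\tau}\qquad\text{on all of }V_m .
\end{equation}
Fix $\e>0$ with $k+\e<k'$. Let $\beta_i\geq0$ be a smooth function on $[0,1]$ with integral $1$ and support in $(\frac{i-1}k,\frac ik)$. For $\theta\in[0,1]$ define
\begin{align*}
h_0&=\e+L\sum_iH_i, & h_1&=\e+L\sum_i\beta_i(\theta)H_i,\\
h_2&=\e+\sum_i\beta_i(\theta)\,w_i^{\tau}\circ\rho_{-\e\theta}, & h_3&=\e+\sum_i\beta_i(\theta).
\end{align*}
The $\beta_i$ vanish near $0$ and $1$, so these are smooth positive functions on $\Sp\x V_m$. Since $h_0\geq L$ over $K$, we have $\mathcal{X}_L\subset\U(h_0)\cap\mathcal{Z}_A$.\\

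\textbf{Step 1.} We move the pieces into different sectors. Consider the family $(1-a)h_0+ah_1$. It is positive, and equals $\e$ outside $A\x\Sp$. It is a combination of the commuting Hamiltonians $1,H_1,\dots,H_k$, with coefficients that depend on $\theta$ and have integrals $\e,L,\dots,L$. So its time-one map does not depend on $a$. By \textbf{Lemma \ref{path}}, there is $\Psi'_L\in\G$ which preserves $\mathcal{Z}_A$ and carries $\U(h_0)$ onto $\U(h_1)$.\\

\textbf{Step 2.} We enlarge the domain. The functions $H_i$ are invariant under the Reeb flow, so (\ref{dominate}) gives $LH_i\leq w_i^\tau\circ\rho_{-\e\theta}$. Thus $h_1\leq h_2$, and $\U(h_1)\subset\U(h_2)$.\\

\textbf{Step 3.} We undo the conjugations. Consider the family
$$
h^a=\e+\sum_i\beta_i(\theta)\,w_i^{(1-a)\tau}\circ\rho_{-\e\theta},
$$
which joins $h_2$ to $h_3$. It is positive, and equals $h_3$ outside $A\x\Sp$. Put $b_i(\theta)=\int_0^\theta\beta_i$ and
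$$
\gamma^a_\theta=\big(\psi_i^{(1-a)\tau}\big)^{-1}\,\rho_{b_i(\theta)}\,\psi_i^{(1-a)\tau}\qquad\text{for }\ \tfrac{i-1}k\leq\theta\leq\tfrac ik .
$$
Because $\rho_1=Id$, this is the identity near every $\theta=i/k$, so $\gamma^a$ is a smooth loop. By \textbf{Lemma \ref{loop}} its Hamiltonian is $\sum_i\beta_i(\theta)w_i^{(1-a)\tau}$. Hence $h^a$ generates the path $\rho_{\e\theta}\circ\gamma^a_\theta$, whose time-one map is $\rho_\e$ for every $a$. By \textbf{Lemma \ref{path}}, there is $\Psi''_L\in\G$ which preserves $\mathcal{Z}_A$ and carries $\U(h_2)$ onto $\U(h_3)$.\\

\textbf{Step 4.} We round off the last factor. We have $\U(h_3)\cap\mathcal{Z}_A=A\x\Delta\x\Sp$, where $\Delta=\{u\leq h_3(\theta)\}$ is a smooth closed disc in $\C$ of area $k+\e<k'$. A compactly supported Hamiltonian isotopy of $\C$ moves $\Delta$ into $B^2(k')$. Multiply its Hamiltonian by a compactly supported function on $\R^{2m}$ that equals $1$ near $A$, and lift the resulting isotopy. We get $\Psi\in\G$, independent of $L$, which maps $A\x\Delta\x\Sp$ into $\mathcal{T}$.\\

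The composition $\Phi_L=\Psi\circ\Psi''_L\circ\Psi'_L$ maps $\mathcal{X}_L$ into $\mathcal{T}$. It depends smoothly on $L$ by the last assertion of \textbf{Lemma \ref{path}}.
\end{proof}

\subsection{Passing to Infinite Length}\ \\

\begin{proof}[Proof of \textbf{Theorem \ref{principle}}]
Let $j\geq1$ be an integer. For $L\in[j,j+1]$ we have $\Phi_L(\mathcal{X}_j)\subset\mathcal{T}$. Cutting off the isotopy $L\mapsto\Phi_L\circ\Phi_j^{-1}$, we obtain $g_j\in\G$, supported in $\mathcal{T}$, with $\Phi_{j+1}=g_j\circ\Phi_j$ on $\mathcal{X}_j$. Put
$$
\Theta_j=g_1^{-1}\circ\dots\circ g_{j-1}^{-1}\circ\Phi_j\in\G .
$$
Then $\Theta_j(\mathcal{X}_j)\subset\mathcal{T}$, and $\Theta_{j+1}=\Theta_j$ on $\mathcal{X}_j$. Together these maps define $\Theta:K\x\R^2\x\Sp\to\mathcal{T}$, as required in \textbf{Definition \ref{sq}}.
\end{proof}

\section{Proof of Squeezability}\label{proof}

\subsection{Cylinders over Balls}\ \\

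\begin{proof}[Proof of \textbf{Theorem \ref{main}}]
Put $m=n-1$. Since
$$
1+\frac{R-1}{1-R/k}=\frac{R(k-1)}{k-R}<R',
$$
we can choose $R_1>R$ and $\delta\in(R/k,1)$ with $1+\frac{R_1-1}{1-\delta}<R'$. Let $\chi,\eta:\R\to[0,1]$ be smooth functions such that $\chi=1$ on $[0,R/k]$, $\chi=0$ on $[\delta,\infty)$, $\eta=1$ on $[0,R]$ and $\eta=0$ on $[R_1,\infty)$. Set
$$
H_i=\chi(x_i)\,\eta(x_1+\dots+x_m),\qquad i=1,\dots,k .
$$
These are functions of the action coordinates, so they Poisson commute. By \textbf{Corollary \ref{ballshrink}} their supports are shrinkable in $B^{2m}(R')$. At each point of $\Bc^{2m}(R)$, one of $x_1,\dots,x_k$ is at most $R/k$, so $\sum H_i\geq1$ there. Now apply \textbf{Theorem \ref{principle}}.
\end{proof}

To pass from this product target to a ball, we use a symplectic embedding. The notation is explained in the \textbf{Appendix}. Embeddings of this kind are due to Buse and Hind \cite{BH}; we include the short derivation of the one we need.

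\begin{lem}\label{ellipsoid}
$E(1,\dots,1,2^n)\hookrightarrow E(2,\dots,2)$ in $\R^{2n}$.
\end{lem}

\begin{proof}
Let $b\geq1$. Given integers $i,j\geq0$, write $j=2j'+e$ with $e\in\{0,1\}$. The map $(i,j)\mapsto(2i+e,j')$ is injective, and $(2i+e)+2bj'\leq2i+bj$. Hence $N(1,2b)\leq N(2,b)$ termwise, and $E(1,2b)\hookrightarrow E(2,b)$ by \textbf{Proposition \ref{mcduff}}. Apply this with $b=2^{n-1},2^{n-2},\dots,2$. At each step use the last coordinate together with a coordinate whose parameter is still $1$, and suspend by \textbf{Proposition \ref{suspension}}.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{packing}}]
Take $k=n-1$ in \textbf{Theorem \ref{main}}. Since $C>C_n(R)$, we can choose $R'$ and $k'$ as in that theorem so that $r:=R'+2^{-n}k'$ satisfies $2r<C$. Then
$$
B^{2n-2}(R')\x B^2(k')\subset E(r,\dots,r,2^nr).
$$
By \textbf{Lemma \ref{ellipsoid}} and \textbf{Proposition \ref{extension}}, a compactly supported Hamiltonian diffeomorphism maps this ellipsoid into $B^{2n}(C)$. Composing its lift with the squeezing of \textbf{Theorem \ref{main}} proves the first assertion. The second follows by restriction.

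If $n\geq2R+2$, take $k=\lceil2R\rceil$. Then $k<2R+1\leq n-1$, and
$$
\frac{R(k-1)}{k-R}=R+\frac{R(R-1)}{k-R}\leq2R-1 .
$$
So we can choose $R'$ and $k'$ with $R'+k'\leq4R$, and then $B^{2n-2}(R')\x B^2(k')\subset B^{2n}(4R)$.
\end{proof}

\begin{proof}[Proof of \textbf{Corollary \ref{recurrence}}]
Choose $R_1\in(R,n-1)$ with $C>C_n(R_1)$, and let $\Theta$ squeeze $\Bc^{2n-2}(R_1)\x\R^2\x\Sp$ into $B^{2n}(C)\x\Sp$. Put $\mathcal{B}=\Theta(B_0\x\Sp)$; by \textbf{Definition \ref{sq}} this is the image of $B_0\x\Sp$ under an element of $\G$. Given $N$, cut off a translation flow in the last coordinate to get a Hamiltonian isotopy, compactly supported in $B^{2n-2}(R_1)\x\R^2$, whose time-one map sends $B_j$ to $B_{j+1}$ for $0\leq j<N$. Lift it to $V_n$, and conjugate by an element of $\G$ that agrees with $\Theta$ on its support and on $B_0\x\Sp$.
\end{proof}

\subsection{General Cylinders}\ \\

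\begin{proof}[Proof of \textbf{Theorem \ref{general}}]
Since $F$ is proper, each point of $F(K)$ has a compact neighborhood whose preimage is compact and can be moved into $\{x_1<1\}$ by a compactly supported Hamiltonian diffeomorphism. By \textbf{Proposition \ref{shrink}}, this preimage is shrinkable in a large ball. Choose finitely many smooth functions $\chi_i:\R^d\to[0,1]$, each supported in such a neighborhood, with $\sum\chi_i\geq1$ on $F(K)$. The functions $H_i=\chi_i\circ F$ Poisson commute, so \textbf{Theorem \ref{principle}} applies with $\Omega$ a large ball.

For the last assertion take $F=(x_1,\dots,x_m)$. A fiber that meets $K$ lies in some $\{x_i<1\}$, and on a compact set a permutation of the coordinates is realized by a compactly supported Hamiltonian diffeomorphism.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{several}}]
For $\delta>0$ and $b=(b_1,\dots,b_{m+\ell})$ with all $b_l\geq1$, put
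$$
Q(\delta,b)=\Big\{\min_{i\leq m}x_i\leq\delta,\quad x_l\leq b_l\ \text{ for all }l\Big\}\subset\R^{2(m+\ell)} .
$$
We claim the following. Let $1\leq j\leq\ell$ and $\delta<1/j$. There is a constant $c\geq1$, depending only on $j$ and $\delta$, such that for every $b$ some element of $\G$ maps $Q(\delta,b)\x\Sp$ into $Q(\frac2{2j-1},b')\x\Sp$, where $b'_{m+j}=m+1$ and $b'_l=cb_l$ for $l\neq m+j$.

The map $(z,t)\mapsto(\sqrt j\,z,jt)$ is a $j$-fold covering of $V_{m+\ell}$ by itself which multiplies $\alpha$ by $j$. Compactly supported contact isotopies lift through it. So it suffices to prove the claim after multiplying all action coordinates by $j$. Single out $z_{m+j}$ as the last factor, and let $l$ range over the remaining indices. Fix $\delta_1\in(j\delta,1)$ and put $c=3/(1-\delta_1)$. For $i\leq m$, choose a function $H_i$ of the action coordinates $x_l$, with values in $[0,1]$, which equals $1$ on $\{x_i\leq j\delta,\ x_l\leq jb_l\}$ and is supported in $\{x_i\leq\delta_1,\ x_l\leq2jb_l\}$. By (\ref{trace}), its support is shrinkable in
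$$
\Omega=\Big\{\min_{i\leq m}x_i<\tfrac{2j}{2j-1},\quad x_l<cjb_l\ \text{ for all }l\Big\}.
$$
\textbf{Theorem \ref{principle}}, with $k=m$ and $k'=m+1$, squeezes $Q(j\delta,jb)\x\Sp$ into $\Omega\x B^2(m+1)\x\Sp$. This proves the claim.

Now $X$ lies in some $Q(\delta,b)$, where $\delta<1/\ell$ and $b_1,\dots,b_m$ depend only on $K$. Apply the claim for $j=\ell,\ell-1,\dots,1$ in turn, which is possible because $\frac2{2j-1}<\frac1{j-1}$ for $j\geq2$. Each step resets one of $b_{m+1},\dots,b_{m+\ell}$ to $m+1$ and multiplies the other bounds by a constant independent of $X$. After $\ell$ steps, no bound depends on $X$.
\end{proof}

\section{Appendix}\label{appendix}

We list the results on symplectic embeddings used in \textbf{section \ref{proof}}. They are needed only for the constant $C_n(R)$.

Let $E(a_1,\dots,a_n)=\{\sum_ix_i/a_i\leq1\}$. We write $E(a)\hookrightarrow E(a')$ if, for every $\mu>1$, some neighborhood of $E(a)$ embeds symplectically into $E(\mu a')$. This relation is transitive, and is preserved by permuting the parameters of either ellipsoid and by scaling both by the same factor. Let $N(a,b)$ be the sequence of the numbers $ia+jb$, for integers $i,j\geq0$, arranged in nondecreasing order with repetitions.

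\begin{prop}[McDuff \cite{Mc}]\label{mcduff}
If $N(a,b)\leq N(c,d)$ termwise, then $E(a,b)\hookrightarrow E(c,d)$.
\end{prop}

\begin{prop}[Buse-Hind \cite{BH}]\label{suspension}
If $E(a,b)\hookrightarrow E(c,d)$, then for all $a_3,\dots,a_n>0$ we have $E(a,b,a_3,\dots,a_n)\hookrightarrow E(c,d,a_3,\dots,a_n)$.
\end{prop}

\begin{prop}[Extension after restriction, see \cite{Sch}]\label{extension}
If $\varphi$ is a symplectic embedding into $\R^{2n}$ of a neighborhood of a closed ellipsoid $E\subset\R^{2n}$, then some compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ agrees with $\varphi$ on $E$.
\end{prop}

\end{document}
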